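\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\newcommand{\HH}{\mathscr H}
\newcommand{\OO}{\mathscr O}
\newcommand{\KK}{\mathscr K}
\newcommand{\Lie}{\mathcal L}
\newcommand{\So}{\mathring S}

\begin{document}
\numberwithin{equation}{section}

\title[Hodge-type spaces and Anderson's conjecture]{On the Hodge-type spaces of the linearized Einstein complex and Anderson's conjecture on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Einstein metric on a compact $n$-manifold $M$ induces a conformal class and a mean curvature on $\partial M$. Anderson conjectured that the resulting boundary map is regular at a generic Einstein metric. Assuming $\pi_1(M,\partial M)=0$, An and Huang proved this for $n=3$ and obtained partial results for $n>3$. We prove the conjecture for smooth metrics in all dimensions and for all Einstein constants. For $n\geq4$ no topological assumption is needed. The proof uses the Hodge-type decomposition given by a regular boundary value problem for the linearized Einstein complex. We show that on a generic subdomain the Hodge-type space is the first relative cohomology group with coefficients in the local Killing fields, and that for $n\geq 4$ this group can be removed by a small Einstein deformation. It also follows that the moduli space need not be a manifold when $\pi_1(M,\partial M)\neq0$, which answers a question of Anderson.
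\end{abstract}
\maketitle

\section{\bf Introduction}

Let $M$ be a compact connected manifold of dimension $n=m+1\geq3$ with nonempty boundary $\Sigma$, and fix $\lambda\in\mathbb R$. Denote by $\mathbb E$ the set of Riemannian metrics on $M$, smooth up to the boundary, which satisfy
\begin{equation*}
\Ric(g)=\lambda g.
\end{equation*}
It carries the $C^\infty$ topology; metrics of finite regularity are not considered in our theorems. The moduli space $\mathscr M$ is the quotient of $\mathbb E$ by the diffeomorphisms which fix $\Sigma$ pointwise.

Prescribing the induced metric $\gamma$ on $\Sigma$ is not an elliptic problem. Anderson \cite{An} discovered that prescribing the conformal class $[\gamma]$ and the mean curvature $H$ is elliptic (see also \cite{Wi} for the role of these data in Euclidean gravity). Suppose that $\pi_1(M,\Sigma)=0$, i.e., $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(M)$ is onto. Anderson proved that $\mathscr M$, if nonempty, is then a manifold, and that
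\begin{equation*}
\Pi(g)=([\gamma],H)
\end{equation*}
is a Fredholm map of index zero. This does not say that the problem can be solved for all data near $\Pi(g)$. The differential of $\Pi$ may have a kernel, as it does for the round Euclidean ball. The Sard-Smale theorem does not help, since it allows a whole open set of critical points with meagre image.

Anderson conjectured that $\Pi$ is regular at a generic point of $\mathscr M$; we refer to \cite{AH} for this conjecture. An and Huang \cite{AH} proved that $\Pi$ is generically a local diffeomorphism when $n=3$, where Einstein metrics have constant curvature. For $n>3$ they obtained similar results for Ricci-flat and negative Einstein metrics, under additional nondegeneracy conditions on the boundary. Anderson also asked whether $\mathscr M$ is still a manifold without the assumption on $\pi_1$ \cite[\S1]{An}. We settle both problems.

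We follow the scheme which Chang, Markina and Wang \cite{CMW} used for the $k$-Cauchy-Fueter complexes, the Euclidean form of the massless field equations. They attach a regular boundary value problem to the Laplacian of the complex and deduce a Hodge-type decomposition. A non-homogeneous equation is then solvable exactly when its right hand side is compatible and orthogonal to a finite dimensional space. Our complex is
\begin{equation}\label{eq:complex}
C^\infty(TM)\xrightarrow{\ K\ }C^\infty(S^2T^*M)\xrightarrow{\ L\ }C^\infty(S^2T^*M)\xrightarrow{\ \beta\ }C^\infty(T^*M),
\end{equation}
where, for $g\in\mathbb E$,
\begin{equation*}
KY=\Lie_Yg,\qquad Lh=\Ric'(h)-\lambda h,\qquad \beta h=\dv h-\tfrac12d\tr h.
\end{equation*}
Primes denote linearizations, and vectors are identified with covectors. Let $h^T$ be the restriction of $h$ to $T\Sigma$, and let ${}^\circ$ denote the trace-free part. The linearization of $\Pi$ is
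\begin{equation*}
Bh=\big((\gamma^{-1}h^T)^\circ,\ H'(h)\big).
\end{equation*}
We put $\square=2L-K\beta$ and define the {\it Hodge-type space}
\begin{equation}\label{eq:H}
\HH(g)=\{h\in C^\infty(S^2T^*M);\ \square h=0,\ \beta h|_\Sigma=0,\ Bh=0\}.
\end{equation}
The metric $g$ is called {\it nondegenerate} if $\HH(g)=0$.

\begin{thm}\label{thm:main}
Let $\lambda\in\mathbb R$. Suppose that $n\geq4$, or that $n=3$ and $\pi_1(M,\Sigma)=0$. Then
\begin{itemize}
\item[(1)] the nondegenerate metrics form an open and dense subset of $\mathbb E$;
\item[(2)] at a nondegenerate metric $g$, the map $\Pi$ is a local diffeomorphism on $\mathscr M$. Namely, all smooth boundary data near $\Pi(g)$ are attained by Einstein metrics near $g$ which depend smoothly on the data, and two Einstein metrics near $g$ with the same data differ by a diffeomorphism fixing $\Sigma$.
\end{itemize}
\end{thm}

For $n=3$ the topological assumption cannot be omitted (see \S\ref{sec:examples}).

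To prove Theorem \ref{thm:main}, we first compute the Hodge-type space of a generic subdomain. The germs of Killing fields of $g$ form a locally constant sheaf $\KK_g$. The group $H^1(M,\Sigma;\KK_g)$ vanishes if $\pi_1(M,\Sigma)=0$.

\begin{thm}\label{thm:generic}
Let $n\geq3$ and $g\in\mathbb E$. There are embeddings $F:M\to\inte M$, arbitrarily $C^\infty$ close to the identity, such that
\begin{equation*}
\HH(F^*g)\cong H^1(M,\Sigma;\KK_g).
\end{equation*}
\end{thm}

When this group is nonzero, we have to study the Einstein equation to second order. The same analysis gives the following result. By the {\it tangent cone} of $\mathbb E$ at a metric we mean the set of velocities of smooth curves in $\mathbb E$ through it.

\begin{thm}\label{thm:singular}
Let $n\geq4$, $g\in\mathbb E$ and $H^1(M,\Sigma;\KK_g)\neq0$. Then every neighborhood of $g$ in $\mathbb E$ contains a metric at which the tangent cone is not a linear space, even modulo the tensors $KY$ with $Y|_\Sigma=0$. In particular, Anderson's manifold theorem fails for $M=S^{n-1}\times[0,1]$ and every $\lambda$.
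\end{thm}

Several ideas below come from earlier work. Varying the domain inside a fixed Einstein manifold and differentiating a family of kernel elements is the method of An and Huang \cite{AH}; for scalar equations it is classical (cf. \cite{He}). Anderson \cite[Remark 2.6]{An} noticed that local Killing fields are the reason for the assumption on $\pi_1$, and that his linearized operator is not onto for a flat $T^{n-1}\times[0,1]$. The quadratic forms in section 5 are Riemannian analogues of the Taub charges in the theory of linearization stability \cite{Mo} \cite{FMM}. For generic absence of Killing fields in the Lorentzian case, see \cite{BCS}.

There are three new points. The first is the pointwise identity \eqref{eq:pointwise}, which shows that one sharp saddle point on each boundary component is enough to kill a persistent kernel. Such points cannot be created by $C^2$ small perturbations. The second point is that analytic continuation in the domain carries the conclusion back to $C^\infty$ small perturbations. The third is that the quadratic obstructions have infinite positive and negative index when $n\geq4$.

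In section 2, we derive Green's formula and describe the tensors which are locally pure gauge. In section 3, we check the Shapiro-Lopatinskii condition and obtain the Hodge-type decomposition. In section 4, we vary the domain. Section 5 deals with the case $H^1(M,\Sigma;\KK_g)\neq0$. The main theorems are proved in section 6.

\section{\bf The linearized Einstein complex}

\subsection{The associated Laplacian}
Let $g\in\mathbb E$, and write $(\cdot,\cdot)$ for the $L^2$ inner product on $M$. Put $Gh=h-\frac12(\tr h)g$. The map $G$ is symmetric, it is invertible since $n\geq3$, and $\beta=\dv G$. The standard variation formulas \cite[1.K]{Be} give
\begin{equation}\label{eq:identities}
\begin{gathered}
LK=0,\qquad \beta L=0,\qquad \square=\nabla^*\nabla+(\text{terms of order zero}),\\
P:=\beta K=-\nabla^*\nabla+\lambda,\qquad \beta\square=-P\beta .
\end{gathered}
\end{equation}
We say that $P$ is {\it invertible} if its Dirichlet problem is uniquely solvable. In that case \eqref{eq:identities} implies
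\begin{equation}\label{eq:gauge}
\beta\square h=0,\quad\beta h|_\Sigma=0\qquad\Longrightarrow\qquad\beta h=0,\quad \square h=2Lh,
\end{equation}
for $h$ in the Sobolev space $H^2(M)$, and so $\HH(g)=\{h;\ Lh=0,\ \beta h=0,\ Bh=0\}$.

If $Y|_\Sigma=0$, the tensor $KY$ changes neither $\gamma$ nor the second fundamental form. Recall also that a Killing field which vanishes on a hypersurface vanishes identically. Hence $K$ maps the Dirichlet kernel of $P$ injectively into $\HH(g)$, and $P$ is invertible at every nondegenerate metric.

\subsection{Green's formula}
Let $\nu$ be the outer unit normal and $S=\nabla\nu$ the shape operator of $\Sigma$. Then $H=\tr S$, and we write $\So$ for the trace-free part of $S$. A tensor $k$ with $Bk=0$ determines a function $\phi$ and a symmetric trace-free endomorphism $\tau$ on $\Sigma$ by
\begin{equation}\label{eq:phitau}
k^T=2\phi\gamma,\qquad \tau=S'(k).
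\end{equation}

\begin{lem}\label{lem:green}
Suppose that $k$ is smooth, $Lk=0$ and $Bk=0$. Then for all $h\in H^2(M)$,
\begin{equation}\label{eq:green}
(GLh,k)=\int_\Sigma\langle\tau+m\phi\So,\gamma^{-1}h^T\rangle+2(m-1)\phi H'(h).
\end{equation}
If $R$ and $\Delta=\dv\nabla$ are the scalar curvature and the Laplacian of $\gamma$, then
\begin{equation}\label{eq:lingauss}
(m-1)\Delta\phi+R\phi=\langle\So,\tau\rangle.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $h$ is smooth. The action
\begin{equation*}
\mathcal A(g)=\int_M\big({\rm scal}_g-(n-2)\lambda\big)\,dv_g+2\int_\Sigma H\,dv_\gamma
\end{equation*}
has, at any metric, the first variation
\begin{equation*}
\mathcal A'(h)=-(G(\Ric-\lambda g),h)-\theta(h),\qquad\theta(h)=\int_\Sigma\tr\big((S-H)\gamma^{-1}h^T\big)\,dv_\gamma .
\end{equation*}
Let $\delta_k$ denote the derivative with respect to the metric in the direction $k$. The symmetry of $\mathcal A''$ and $Lk=0$ give $(GLh,k)=\delta_k\theta(h)-\delta_h\theta(k)$. Put $e=\gamma^{-1}h^T$. By \eqref{eq:phitau} and $H'(k)=0$,
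\begin{equation*}\begin{split}
\delta_k\theta(h)&=\int_\Sigma\langle\tau+(m-2)\phi(S-H),e\rangle,\\
\delta_h\theta(k)&=\int_\Sigma2\phi\Big((1-m)H'(h)-\langle S-H,e\rangle+\tfrac12(1-m)H\tr e\Big).
\end{split}\end{equation*}
Subtract and use $m(S-H)=m\So-(m-1)H$ to get \eqref{eq:green}.

The Gauss equation for an Einstein metric reads
\begin{equation}\label{eq:gauss}
R=(m-1)\lambda+\tfrac{m-1}mH^2-|\So|^2 .
\end{equation}
It may be linearized in the direction $k$, because $Lk=0$. Since $R'(k)=-2(m-1)\Delta\phi-2R\phi$, this gives \eqref{eq:lingauss}.
\end{proof}

\subsection{Tensors which are locally pure gauge}
We call $h$ {\it pure gauge} on an open set if $h=KY$ there for some $Y\in H^1_{\rm loc}$, and we call $Y$ a {\it primitive} of $h$. A primitive satisfies
\begin{equation}\label{eq:prolong}
\nabla_i\nabla_jY_l=\tfrac12(\nabla_ih_{jl}+\nabla_jh_{il}-\nabla_lh_{ij})+({\rm Rm}*Y)_{ijl}.
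\end{equation}
Along a curve this is a linear ODE for $(Y,\nabla Y)$. The next lemma is Nomizu's continuation argument \cite{No}.

\begin{lem}\label{lem:continuation}
Let $X$ be a connected Einstein manifold without boundary. Suppose that $h\in L^2_{\rm loc}(X)$ satisfies $Lh=0$ and is pure gauge on a nonempty open set. Then each germ of a primitive of $h$ continues uniquely along every path in $X$. In particular, $h$ is pure gauge on $X$ if $X$ is simply connected.
\end{lem}

\begin{proof}
The metric is real analytic in harmonic coordinates \cite{DK}. Let $O$ be a small analytic coordinate ball. It suffices to extend a primitive from a ball $O_1\subset O$ to $O$.

Solve $PY_0=\beta h$ with $Y_0\in H^1_0(O)$, and put $h_1=h-KY_0$. Then $\square h_1=0$, so $h_1$ is analytic. Let $Y_1$ be a primitive of $h_1$ on $O_1$. It is smooth by \eqref{eq:prolong}. Integrating \eqref{eq:prolong} along the rays from the center of $O_1$, we obtain an analytic field $Y_2$ on $O$ which equals $Y_1$ on $O_1$. The analytic tensor $KY_2-h_1$ vanishes on $O_1$, and hence on $O$. Uniqueness follows from \eqref{eq:prolong}.
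\end{proof}

The case $h=0$ shows that $\KK_g$ is locally constant. Define
\begin{equation*}
\OO(g)=\frac{\{k\in C_0^\infty(\inte M);\ k\text{ is locally pure gauge}\}}{\{KY;\ Y\in C_0^\infty(\inte M)\}}.
\end{equation*}
The sheaf of vector fields is fine, so the long exact cohomology sequence gives
\begin{equation*}
\OO(g)\cong H^1_c(\inte M;\KK_g)= H^1(M,\Sigma;\KK_g).
\end{equation*}
Near $\Sigma$, the zero field is a primitive of $k$. The class of $k$ vanishes if and only if the continuation of this primitive along every path from $\Sigma$ to $\Sigma$ ends with the zero germ. Thus $\OO(g)=0$ when $\pi_1(M,\Sigma)=0$.

We call $g\in\mathbb E$ {\it extendible} if $(M,g)$ is a compact domain in a connected Einstein manifold $X$ without boundary.

\begin{lem}\label{lem:cauchy}
Suppose that $g$ is extendible and $P$ is invertible. Then $k\mapsto k-KP^{-1}\beta k$ induces an isomorphism of $\OO(g)$ onto $\{k\in\HH(g);\ \phi=0,\ \tau=0\}$.
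\end{lem}

\begin{proof}
The map is well defined and takes values in this space. If $k=KY$ has compact support in $\inte M$ and $Y|_\Sigma=0$, then $Y$ is a Killing field near $\Sigma$, and so it vanishes there. Hence the map is injective.

Let $k\in\HH(g)$ have $\phi=0$ and $\tau=0$, and let $t$ be the signed distance to $\Sigma$. By solving ODEs along the normal geodesics, we find $W$ with $W|_\Sigma=0$ such that $k_1=k+KW$ satisfies $k_1(\partial_t,\cdot)=0$ near $\Sigma$. Then $k_1$ and $\partial_tk_1$ vanish on $\Sigma$. So the extension of $k_1$ by zero solves $Lk_1=0$ on $X$. By Lemma \ref{lem:continuation}, it is locally pure gauge, and on a two-sided collar of $\Sigma$ it has a primitive $Y$ vanishing outside $M$. By \eqref{eq:prolong}, $Y$ is $C^1$ on the collar and smooth up to $\Sigma$ from the inside. If $\chi$ is a cutoff function on the collar equal to $1$ near $\Sigma$, then $k_1-K(\chi Y)$ represents a preimage of $k$.
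\end{proof}

We say that $g$ is {\it in general position} if it is extendible, $P$ is invertible, and every $k\in\HH(g)$ has $\phi=0$ and $\tau=0$. For such a metric, $\HH(g)\cong\OO(g)$.

\section{\bf The Shapiro-Lopatinskii condition and the Hodge-type decomposition}

\subsection{Checking the Shapiro-Lopatinskii condition}
Consider the operator
\begin{equation*}
\mathcal Th=(\square h,\ \beta h|_\Sigma,\ Bh)
\end{equation*}
on Sobolev or H\"older spaces. The following proposition is due to Anderson \cite{An}. We include the short verification.

\begin{prop}\label{prop:regular}
The boundary value problem defined by $\mathcal T$ is regular. The operator $\mathcal T$ is Fredholm of index zero, and its kernel is $\HH(g)$.
\end{prop}

\begin{proof}
There are $n(n+1)/2$ unknowns and equally many boundary conditions. We check the condition for $\square+z^2$ with a real parameter $z$. Freeze the coefficients, and use coordinates $x_0>0$, $x_1,\ldots,x_m$ on the half space. For $(\xi,z)\neq0$, the decaying solutions are
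\begin{equation*}
h=e^{i\xi\cdot x-\mu x_0}a,\qquad\mu=(|\xi|^2+z^2)^{1/2},
\end{equation*}
where $a$ is a constant symmetric matrix. The first component of $Bh=0$ says that $a_{jl}=c\delta_{jl}$ for $j,l\geq1$. Put $w=\sum_{j\geq1}i\xi_ja_{0j}$. Up to sign, the principal part of $H'(h)$ is $\sum_{j\geq1}(\frac12\partial_0h_{jj}-\partial_jh_{0j})$. So the remaining conditions are
\begin{equation*}
w+\tfrac12m\mu c=0,\qquad -\tfrac12\mu a_{00}+w+\tfrac12m\mu c=0,\qquad
\mu a_{0j}=i\xi_j\big(c-\tfrac12mc-\tfrac12a_{00}\big).
\end{equation*}
The first two give $a_{00}=0$. The third then gives $2\mu w=(m-2)|\xi|^2c$. Hence $(m\mu^2+(m-2)|\xi|^2)c=0$, and $a=0$.

For $z=0$ this is the Shapiro-Lopatinskii condition. It yields the Fredholm property and regularity up to the boundary \cite[\S20.1]{Ho}. By ellipticity with a parameter \cite{AV}, the problem for $\square+z^2$ is uniquely solvable when $z$ is large. It is a compact perturbation of $\mathcal T$, so the index is zero.
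\end{proof}

When $g$ varies, we identify the trace-free tensors for $\gamma$ with those for a fixed boundary metric by projecting along $\mathbb R\gamma$. Then $\mathcal T$ acts between fixed spaces and depends analytically on $g$. In particular, $\dim\HH(g)$ is upper semicontinuous.

\subsection{The Hodge-type decomposition}
Let $H_b^2$ be the space of $h\in H^2(M)$ with $\beta h|_\Sigma=0$ and $Bh=0$. The next proposition is the counterpart for \eqref{eq:complex} of \cite[Theorems 1.1 and 1.2]{CMW}. For a Lorentzian version of its second part, see \cite{Hi}.

\begin{prop}\label{prop:hodge}
{\rm(1)} If $P$ is invertible, there is an orthogonal decomposition
\begin{equation*}
L^2(M,S^2T^*M)=G\square H^2_b\oplus\HH(g).
\end{equation*}

{\rm(2)} Let $g$ be in general position and $T\in L^2(M)$. The equation $GLh=T$ has a solution $h\in H^2(M)$ if and only if $\dv T=0$ in $\inte M$ and $T\perp\HH(g)$. In that case there is a solution with $\|h\|_{H^2}\leq C\|T\|_{L^2}$, which is smooth if $T$ is.

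{\rm(3)} If $g$ is in general position, the smooth solutions of $Lh=0$ are dense in the $H^2$ solutions.
\end{prop}

\begin{proof}
(1) By Proposition \ref{prop:regular}, $G\square H_b^2$ is closed and has codimension at most $\dim\HH(g)$. For $h\in H^2_b$ and $k\in\HH(g)$,
\begin{equation*}
(G\square h,k)=2(GLh,k)+2(\beta h,\beta k)=0
\end{equation*}
by \eqref{eq:green} and $\beta k=0$. The decomposition follows.

(2) The conditions are necessary by $\beta L=0$ and \eqref{eq:green}. If they hold, use (1) to solve $G\square h=2T$ with $h\in H^2_b$ and $h\perp\HH(g)$. Then $\beta\square h=2\dv T=0$, so $GLh=T$ by \eqref{eq:gauge}. The estimate and the smoothness follow from Proposition \ref{prop:regular}.

(3) Let $Lh=0$, and let $h_j\to h$ in $H^2$ with $h_j$ smooth. Subtract from $h_j$ the solution given by (2) for $T=GLh_j$. This correction is smooth and tends to zero in $H^2$.
\end{proof}

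\section{\bf Variation of the domain}

\subsection{A pointwise identity}

\begin{prop}\label{prop:hadamard}
Let $M$ be a compact domain in an Einstein manifold $(X,g)$. Suppose that $P$ is invertible, and that $\dim\HH(F^*g)=\dim\HH(g)$ for all embeddings $F:M\to X$ which are $C^\infty$ close to the inclusion. Then every $k\in\HH(g)$ satisfies, on $\Sigma$,
\begin{equation}\label{eq:hadamard}
|\tau|^2-(m-2)\phi\langle\So,\tau\rangle+\tfrac12(m-1)(m+2)\Delta(\phi^2)=0
\end{equation}
and
\begin{equation}\label{eq:pointwise}
|\tau+2\phi\So|^2+(m-1)(m+2)|\nabla\phi|^2=V\phi^2,
\end{equation}
where
\begin{equation}\label{eq:V}
V=(m-1)(m+2)\Big(\lambda+\frac{H^2}m\Big)-(m-2)|\So|^2.
\end{equation}
\end{prop}

\begin{proof}
Fix $f\in C^\infty(\Sigma)$. Let $F_s$ be the flow of a compactly supported vector field on $X$ which equals $f\nu$ on $\Sigma$. Put $g_s=F_s^*g$, and mark the operators of $g_s$ by the subscript $s$. For small $s$, the operator $P_s$ is invertible and the kernel of $\mathcal T_s$ has constant dimension. So there is a family $k_s\in\HH(g_s)$ with $k_0=k$, which is smooth in $s$ with values in a Sobolev space of order as high as we wish.

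Choose $W$ with $W|_\Sigma=0$ and $(k+KW)(\nu,\cdot)=0$ on $\Sigma$, and replace $k_s$ by $k_s+K_sW$. This does not change $\phi$ and $\tau$, and now
\begin{equation*}
L_sk_s=0,\qquad B_sk_s=0,\qquad k(\nu,\cdot)|_\Sigma=0.
\end{equation*}
Extend $k$ smoothly to $X$, and put
\begin{equation*}
h=\partial_s|_{s=0}(k_s-F_s^*k).
\end{equation*}
At each interior point of $M$, we have $L_sF_s^*k=F_s^*Lk=0$ for small $s$. Therefore
\begin{equation}\label{eq:hdot}
Lh=0,\qquad Bh=-\partial_s|_{s=0}B_s(F_s^*k).
\end{equation}

To compute the last term, let $\gamma_s^\varepsilon$, $S_s^\varepsilon$ and $H_s^\varepsilon$ be the boundary quantities of the metric $F_s^*(g+\varepsilon k)$. The vector $\nu$ is the unit normal of $\Sigma$ for all the metrics $g+\varepsilon k$. So at $s=0$ the formulas for normal variations give
\begin{equation*}
\partial_s\gamma^\varepsilon_s=2f\gamma^\varepsilon_0 S^\varepsilon_0,\qquad
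\partial_sH^\varepsilon_s=-\Delta_{\gamma_0^\varepsilon}f-\big(\tr (S_0^\varepsilon)^2+\Ric(g+\varepsilon k)(\nu,\nu)\big)f.
\end{equation*}
We differentiate at $\varepsilon=0$. We have $\Ric'(k)(\nu,\nu)=\lambda k(\nu,\nu)=0$, and the variation of $\Delta f$ is $-2\phi\Delta f+(m-2)\langle\nabla\phi,\nabla f\rangle$. Moreover,
\begin{equation*}
\partial_s\big((\gamma_s^\varepsilon)^{-1}\partial_\varepsilon\gamma_s^\varepsilon\big)=-4f\phi S+2f(2\phi S+\tau)=2f\tau
\end{equation*}
at $s=\varepsilon=0$. Thus \eqref{eq:hdot} becomes
\begin{equation*}
(\gamma^{-1}h^T)^\circ=-2f\tau,\qquad H'(h)=-2\phi\Delta f+(m-2)\langle\nabla\phi,\nabla f\rangle+2f\langle\So,\tau\rangle.
\end{equation*}
Insert this in \eqref{eq:green}, whose left hand side vanishes. Integration by parts gives
\begin{equation*}
\int_\Sigma\phi\big(-2\phi\Delta f+(m-2)\langle\nabla\phi,\nabla f\rangle\big)=-\frac{m+2}2\int_\Sigma f\Delta(\phi^2),
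\end{equation*}
and we find
\begin{equation*}
0=-2\int_\Sigma f\Big(|\tau|^2-(m-2)\phi\langle\So,\tau\rangle+\tfrac12(m-1)(m+2)\Delta(\phi^2)\Big).
\end{equation*}
Since $f$ is arbitrary, \eqref{eq:hadamard} holds.

Now write $\frac12\Delta(\phi^2)=\phi\Delta\phi+|\nabla\phi|^2$, and eliminate $\Delta\phi$ by \eqref{eq:lingauss}. The result is
\begin{equation*}
|\tau|^2+4\phi\langle\So,\tau\rangle+(m-1)(m+2)|\nabla\phi|^2=(m+2)R\phi^2.
\end{equation*}
This is \eqref{eq:pointwise} with $V=(m+2)R+4|\So|^2$, and \eqref{eq:V} follows from \eqref{eq:gauss}.
\end{proof}

Call a point of $\Sigma$ a {\it sharp saddle} if $V<0$ there when $m\geq3$, or if $R<0$ there when $m=2$. By \eqref{eq:V} and \eqref{eq:gauss}, any point at which $H=0$ and $|\So|$ is large enough is a sharp saddle.

\begin{lem}\label{lem:saddle}
In the situation of Proposition \ref{prop:hadamard}, suppose that each component of $\Sigma$ contains a sharp saddle. Then $g$ is in general position.
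\end{lem}

\begin{proof}
Let $k\in\HH(g)$. If $m\geq3$, then \eqref{eq:pointwise} shows that $\phi$ vanishes at the sharp saddles, and that $|\nabla\phi|\leq C|\phi|$ on $\Sigma$. Gronwall's inequality gives $\phi\equiv0$. Then $\tau\equiv0$ by \eqref{eq:pointwise}.

If $m=2$, then \eqref{eq:hadamard} reads $|\tau|^2+2\Delta(\phi^2)=0$. Integration gives $\tau\equiv0$, and so $\phi$ is locally constant. By \eqref{eq:lingauss} we have $R\phi=0$, and hence $\phi\equiv0$.
\end{proof}

\subsection{Analytic continuation in the domain}

\begin{prop}\label{prop:general}
For every $g\in\mathbb E$ there are embeddings $F:M\to\inte M$, arbitrarily $C^\infty$ close to the identity, such that $F^*g$ is in general position and $\OO(F^*g)\cong\OO(g)$.
\end{prop}

\begin{proof}
Let $F_0:M\to\inte M$ be an embedding obtained by pushing a collar of $\Sigma$ slightly inwards. Let $\mathcal U$ be the set of smooth vector fields $W$ on $F_0(M)$ with $\|W\|_{C^1}<\delta$. We give this convex set the $C^\infty$ topology. If $\delta$ is small, then
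\begin{equation*}
F_W(x)=\exp_{F_0(x)}W(F_0(x))
\end{equation*}
is an embedding into $\inte M$ for each $W\in\mathcal U$. The metric $g_W=F_W^*g$ is extendible. Since $F_W$ is homotopic to the identity, the local systems $\KK_{g_W}$ and $\KK_g$ are isomorphic, and so $\OO(g_W)\cong\OO(g)$.

The metric $g$ and its exponential map are real analytic on $\inte M$. So along a segment $W_s=(1-s)W_0+sW_1$ in $\mathcal U$, the components of $g_{W_s}$ and their derivatives on $M$ extend holomorphically in $s$ to a neighborhood of $[0,1]$. Hence $\mathcal T$, and $P$ with the Dirichlet condition, form analytic families of Fredholm operators along the segment. For such a family, the dimension of the kernel equals its minimum for all but finitely many $s$. Indeed, locally in $s$ it is the nullity of a finite matrix with analytic entries.

Put $d_0=\min_{W\in\mathcal U}\dim\HH(g_W)$, and consider the open sets
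\begin{equation*}\begin{split}
\mathcal U_1&=\{W\in\mathcal U;\ \dim\HH(g_W)=d_0\},\\
\mathcal U_2&=\{W\in\mathcal U;\ P\text{ is invertible for }g_W\},\\
\mathcal U_3&=\{W\in\mathcal U;\ \text{each component of }\Sigma\text{ has a sharp saddle for }g_W\}.
\end{split}\end{equation*}
Joining an arbitrary point of $\mathcal U$ to a point of $\mathcal U_1$ by a segment, we see that $\mathcal U_1$ is dense. The Dirichlet eigenvalues of $\nabla^*\nabla$ vary continuously and increase strictly when the domain shrinks. So $\mathcal U_2$ is nonempty, and it is dense by the same argument.

The set $\mathcal U_3$ is nonempty as well. Choose a point $p$ on each boundary component of $F_0(M)$. Take $W=\psi\nu$ on the boundary, where $\psi(p)=0$ and $d\psi(p)=0$. The new shape operator at $p$ is $S-\nabla^2\psi(p)$, which can be prescribed at will. Cutting off a quadratic polynomial in a small ball around $p$, we can achieve $\|W\|_{C^1}<\delta$.

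Take $W\in\mathcal U_1\cap\mathcal U_2\cap\mathcal U_3$. Every embedding near $F_W$ has the form $F_{W'}$ with $W'\in\mathcal U_1$. So Lemma \ref{lem:saddle} applies to $g_W$, and Lemma \ref{lem:cauchy} gives $d_0=\dim\OO(g)$. By Lemma \ref{lem:cauchy} and comparison of dimensions, $g_W$ is then in general position for {\it every} $W\in\mathcal U_1\cap\mathcal U_2$. This set is dense, so it contains fields which are arbitrarily small in $C^\infty$.
\end{proof}

\section{\bf The case $H^1(M,\Sigma;\KK_g)\neq0$}

Throughout this section, $n\geq4$ and $g$ is in general position. In particular, $M$ is a domain in an Einstein manifold $X$. Let $\mathscr Z$ be the space of smooth solutions of $Lh=0$ on $M$.

\subsection{Two lemmas on solutions}
The first lemma is a Runge theorem. It is proved by the duality method of Lax and Malgrange (cf. \cite{Ma}). For a compact set $C$, put $\|h\|_C^2=\int_C|h|^2+|\nabla h|^2+|\nabla^2h|^2$.

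\begin{lem}\label{lem:runge}
Let $U\subset X$ be open, connected, simply connected and not contained in $M$. Let $C\subset M\setminus U$ be compact. Suppose that $h\in H^2(M)$ and that $Lh$ has compact support in $U\cap\inte M$. Then $\inf_{v\in\mathscr Z}\|h-v\|_C=0$.
\end{lem}

\begin{proof}
Let $\ell$ be a linear functional on $H^2(M)$ which is continuous for $\|\cdot\|_C$ and vanishes on $\mathscr Z$. By the Hahn-Banach theorem, it suffices to prove that $\ell(h)=0$.

By Proposition \ref{prop:hodge}, the operator $GL:H^2\to L^2$ has closed range and $\ell$ vanishes on its kernel. So $\ell(u)=(GLu,\psi)$ for some $\psi\in L^2(M)$. Extend $\psi$ by zero to $X$. The operator $GL$ is formally self-adjoint, and $\ell$ vanishes on tensors supported in $U$. Hence $L\psi=0$ on $U$. Also $\psi=0$ on $U\setminus M$, so Lemma \ref{lem:continuation} gives $\psi=KY$ on $U$. Since $GLh$ is divergence free with compact support in $U$, we get $\ell(h)=(GLh,KY)=0$.
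\end{proof}

The second lemma is the only place where $n\geq4$ is needed.

\begin{lem}\label{lem:local}
Let $Z$ be a Killing field near $p\in X$ with $Z(p)\neq0$, and let $r\geq1$. For every small enough closed geodesic ball $D$ centered at $p$, there are smooth solutions $w_1,\ldots,w_r$ of $Lw=0$ near $D$ such that $\Lie_Zw_1,\ldots,\Lie_Zw_r$ are linearly independent modulo $K(H^1(D))$.
\end{lem}

\begin{proof}
Multiply $Z$ by a constant and choose normal coordinates so that $Z(p)=\partial_1$. Put $N=n(n+1)/2$. On Euclidean space, let $\mathcal W$ be the span of the $r+N$ tensors
\begin{equation*}
{\rm Re}\big((x_1+ix_2)^j\big)\,(dx_3^2-dx_4^2),\qquad 3\leq j\leq r+N+2.
\end{equation*}
They are harmonic, trace-free and divergence free. If $0\neq w\in\mathcal W$, then $\partial_1w=u(x_1,x_2)(dx_3^2-dx_4^2)$, where $u$ is a polynomial with nonzero Hessian. This tensor is not pure gauge on any ball, because a Euclidean pure gauge tensor satisfies
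\begin{equation*}
\partial_a\partial_bh_{33}+\partial_3^2h_{ab}-\partial_3\partial_ah_{b3}-\partial_3\partial_bh_{a3}=0.
\end{equation*}

Apply Proposition \ref{prop:general}, with $\lambda=0$, to the Euclidean ball of radius $2$. We get a nondegenerate Euclidean domain $D_0$ whose interior contains the closed unit ball. Dilating the coordinates by $1/\varepsilon$ and rescaling, we obtain Einstein metrics $g_\varepsilon$ on $D_0$ and Killing fields $Z_\varepsilon$. They converge smoothly to the Euclidean metric and to $\partial_1$. For small $\varepsilon$, the operators $\mathcal T_\varepsilon$ on $D_0$ are uniformly invertible. For $w\in\mathcal W$, put
\begin{equation*}
w_\varepsilon=w-\mathcal T_\varepsilon^{-1}(\square_\varepsilon w,\ \beta_\varepsilon w|_{\partial D_0},\ 0).
\end{equation*}
Then $w_\varepsilon\to w$ smoothly, and $L_\varepsilon w_\varepsilon=0$ by \eqref{eq:gauge}.

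Let $\mathcal W_\varepsilon\subset\mathcal W$ consist of those $w$ for which $\Lie_{Z_\varepsilon}w_\varepsilon$ is pure gauge for $g_\varepsilon$ on the unit ball. It suffices to show that $\dim\mathcal W_\varepsilon\leq N$ for small $\varepsilon$. Suppose that this fails along a sequence $\varepsilon\to0$. Choose primitives depending linearly on $w\in\mathcal W_\varepsilon$. Then some unit vector of $\mathcal W_\varepsilon$ has a primitive $Y_\varepsilon$ such that $Y_\varepsilon(0)$ and the skew part of $\nabla Y_\varepsilon(0)$ vanish. By \eqref{eq:prolong}, the $Y_\varepsilon$ are bounded in $C^2$. Passing to a limit, we find a unit vector $w\in\mathcal W$ such that $\partial_1w$ is pure gauge. This is a contradiction.
\end{proof}

\subsection{The quadratic obstruction}
For a metric $\widetilde g$ near $g$, define the tensor $\mathcal E(\widetilde g)$ by $\mathcal A'_{\widetilde g}(h)=-(\mathcal E(\widetilde g),h)$ for $h\in C_0^\infty(\inte M)$. Here the inner product is that of $g$. Let $\mathcal E'=GL$ and $\mathcal E''$ be the derivatives of $\mathcal E$ at $g$.

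For $Y\in C_0^\infty(\inte M)$, the invariance of $\mathcal A$ gives $(\mathcal E(\widetilde g),\Lie_Y\widetilde g)=0$. Differentiating twice, we get
\begin{equation}\label{eq:noether}
(\mathcal E''(h,v),KY)+(GLh,\Lie_Yv)+(GLv,\Lie_Yh)=0.
\end{equation}
By density, this holds for $h,v\in H^2(M)$. For a representative $k$ of a class in $\OO(g)$, define the symmetric bilinear form
\begin{equation*}
Q_k(h,v)=(\mathcal E''(h,v),k),\qquad h,v\in H^2(M).
\end{equation*}
It is continuous for $\|\cdot\|_{\supp k}$. By \eqref{eq:noether}, $\mathcal E''(h,v)$ is divergence free for $h,v\in\mathscr Z$. So the restriction of $Q_k$ to $\mathscr Z$ depends only on the class of $k$, and it can also be computed with the corresponding element of $\HH(g)$.

The symmetry of $\mathcal A'''$ gives $Q_k(v,KY)=(\mathcal E''(v,k),KY)=0$ for $v\in\mathscr Z$ and every smooth $Y$. Thus replacing $v$ by $v-KP^{-1}\beta v$ does not affect $Q_k$.

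\begin{prop}\label{prop:index}
If the class of $k$ in $\OO(g)$ is nonzero, then $Q_k$ has infinite positive index and infinite negative index on $\mathscr Z$.
\end{prop}

\begin{proof}
{\it Step 1. Two representatives.} There is a path from $\Sigma$ to $\Sigma$ along which the zero primitive of $k$ continues to a nonzero Killing germ. After a homotopy, the path is an embedded arc which meets $\Sigma$ only at its two ends, and does so transversally. Prolong it slightly in $X$, and take a tubular neighborhood with coordinates $(y,t)$, $|y|<2$, $|t|<2$, in which $M$ is given by $|t|\leq1$. On this tube $k=KY_1$, where $Y_1=0$ near $\{t\leq-1\}$ and $Y_1=Z$ near $\{t\geq1\}$ for a nonzero Killing field $Z$ of the tube.

Let $\eta(y)$ have compact support in $\{|y|<2\}$ and equal $1$ for $|y|\leq1$. Let $\chi_+(t)$ be $0$ for $t\leq-\frac23$ and $1$ for $t\geq-\frac13$. Let $\chi_-(t)$ be $0$ for $t\leq\frac13$ and $1$ for $t\geq\frac23$. Put
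\begin{equation*}
k_\pm=k-K\big(\eta(Y_1-\chi_\pm Z)\big),\qquad U_\pm=\{|y|<1,\ -\tfrac13<\pm t<2\}.
\end{equation*}
Both $k_+$ and $k_-$ represent the class of $k$, and $k_\pm=0$ on $U_\pm$. Moreover,
\begin{equation*}
k_+-k_-=KY,\qquad Y=\eta(\chi_+-\chi_-)Z\in C_0^\infty(\inte M),
\end{equation*}
and $Y=Z$ on $U_+\cap U_-$. Write $Q_\pm$ for $Q_{k_\pm}$.

{\it Step 2. Solutions with sources.} Fix $r$. Choose $D\subset U_+\cap U_-$ and $w_1,\ldots,w_r$ by Lemma \ref{lem:local}. By Korn's inequality, $K(H^1(D))$ is closed in $L^2(D)$. Let $T_a$ be the projection of $\Lie_Zw_a$ to its orthogonal complement, extended by zero outside $D$. The matrix
\begin{equation*}
J_{ab}=(T_a,\Lie_Zw_b)=(T_a,T_b)
\end{equation*}
is positive definite. Each $T_a$ is divergence free on $X$. It is also orthogonal to $\HH(g)$, since the elements of $\HH(g)$ are pure gauge near $D$. By Proposition \ref{prop:hodge}, there are $h_a\in H^2(M)$ with $GLh_a=T_a$.

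{\it Step 3. Almost null solutions.} Multiply $w_b$ by a cutoff function which equals $1$ near $D$ and is supported in $U_+\cap U_-$. Apply Lemma \ref{lem:runge} to the product, with $U=U_-\setminus D$ and $C=D\cup\supp k_-$. We get $v_b^j\in\mathscr Z$ such that
\begin{equation*}
\|v_b^j-w_b\|_D\to0,\qquad\|v_b^j\|_{\supp k_-}\to0\qquad\text{as }j\to\infty.
\end{equation*}
By \eqref{eq:noether},
\begin{equation*}\begin{split}
Q_+(v_a^j,v_b^j)&=Q_-(v_a^j,v_b^j)\longrightarrow0,\\
Q_+(h_a,v_b^j)&=Q_-(h_a,v_b^j)-(T_a,\Lie_Zv_b^j)\longrightarrow-J_{ab}.
\end{split}\end{equation*}
So the matrix of $Q_+$ on $h_1,\ldots,h_r,v_1^j,\ldots,v_r^j$ tends to
\begin{equation*}
\left(\begin{array}{cc}\big(Q_+(h_a,h_b)\big)&-J\\-J&0\end{array}\right).
\end{equation*}
This matrix is invertible and has an isotropic subspace of dimension $r$, so its signature is $(r,r)$. Fix $j$ so large that the signature is already $(r,r)$.

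Finally, apply Lemma \ref{lem:runge} to each $h_a$, with $U=U_+$ and $C=\supp k_+$. It allows us to replace the $h_a$ by elements of $\mathscr Z$ without changing the signature. Since $r$ is arbitrary, the proposition follows.
\end{proof}

Let $d=\dim\OO(g)\geq1$, and regard $Q(v):k\mapsto Q_k(v,v)$ as a quadratic map from $\mathscr Z$ to $\OO(g)^*$. By Proposition \ref{prop:index} and the compactness of the unit sphere of $\OO(g)$, there is a finite dimensional space $\mathscr V\subset\mathscr Z\cap\ker\beta$ such that
\begin{equation}\label{eq:index}
Q_k|_{\mathscr V}\ \text{has negative index greater than }d\ \text{for every nonzero class }k.
\end{equation}
We use the following lemma from \cite[Chapter 20]{AS}. Suppose that $Q$ is a quadratic map from a finite dimensional real space to $\mathbb R^d$, and that every nontrivial linear combination of its components has negative index at least $d$. Then $Q$ has a {\it regular zero}, i.e., a zero at which its differential is onto. By \eqref{eq:index}, our map $Q|_{\mathscr V}$ has a regular zero.

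\subsection{Curves of Einstein metrics}
Fix $0<\alpha<1$. For small $h\in C^{3,\alpha}(M)$, put
\begin{equation}\label{eq:Psi}
\Psi(h)=2\big(\Ric(g+h)-\lambda(g+h)\big)-\Lie_{\beta h}(g+h),
\end{equation}
where $\beta$ is the operator of $g$. Then $\Psi'(0)=\square$. Suppose that $\Psi(h)=0$ and $\beta h|_\Sigma=0$. The Bianchi identity for $g+h$ gives $\beta_{g+h}K_{g+h}(\beta h)=0$, and $\beta_{g+h}K_{g+h}$ is a small perturbation of $P$. Hence
\begin{equation}\label{eq:nonlineargauge}
\Psi(h)=0,\quad\beta h|_\Sigma=0\qquad\Longrightarrow\qquad\beta h=0,\quad\Ric(g+h)=\lambda(g+h).
\end{equation}
Only the invertibility of $P$ is used here.

\begin{prop}\label{prop:curve}
Every regular zero $v_0$ of $Q|_{\mathscr V}$ is the velocity of a smooth curve $g_t\in\mathbb E$ with $g_0=g$, such that $\OO(g_t)=0$ for small $t\neq0$.
\end{prop}

\begin{proof}
For $v\in\mathscr V$ and $w\in C^{3,\alpha}\cap H^2_b$, put
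\begin{equation*}
\Phi(t,v,w)=t^{-2}G\Psi(tv+t^2w)\in C^{1,\alpha}(M).
\end{equation*}
Since $Lv=0$ and $\beta v=0$, this map extends smoothly to $t=0$, with
\begin{equation*}
\Phi(0,v,w)=G\square w+\mathcal E''(v,v).
\end{equation*}
By Proposition \ref{prop:hodge} and elliptic regularity, the first term ranges over all tensors in $C^{1,\alpha}$ orthogonal to $\HH(g)$. The pairing of the second term with $\HH(g)$ is $Q(v)$. So $\Phi(0,v_0,w_0)=0$ for some $w_0$, and at this point the differential of $\Phi$ in $(v,w)$ is onto with finite dimensional kernel. The implicit function theorem gives a smooth curve of zeros $(t,v_t,w_t)$, along which this differential remains onto.

Put $h_t=tv_t+t^2w_t$ and $g_t=g+h_t$. By \eqref{eq:nonlineargauge}, $g_t$ is Einstein and $\beta h_t=0$. The tensor $h_t$ solves the regular elliptic problem
\begin{equation*}
\Psi(h_t)=0,\qquad\beta h_t|_\Sigma=0,\qquad Bh_t=tBv_t,
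\end{equation*}
whose data are smooth. So $g_t$ is a smooth curve in $\mathbb E$, and its velocity is $v_0$.

Fix a small $t\neq0$, and mark the objects of $g_t$ by the subscript $t$. The differential of $\Psi$ at $h_t$ is $u\mapsto2L_tu-K_t\beta u$. By the surjectivity above, it maps $\{u\in C^{3,\alpha};\ \beta u|_\Sigma=0\}$ onto $C^{1,\alpha}$. Let $k$ represent a class in $\OO(g_t)$. Solve the coercive problem
\begin{equation*}
\dv_tK_tY=\dv_tk,\qquad Y|_\Sigma=0,
\end{equation*}
and put $T=k-K_tY$. Choose $u$ with $\beta u|_\Sigma=0$ and $2L_tu-K_t\beta u=G_t^{-1}T$. Applying $\beta_t$ gives $P_t\beta u=0$, so $\beta u=0$ and $T=2G_tL_tu$. Consequently,
\begin{equation*}
(T,T)_t=(T,k)_t=2(u,G_tL_tk)_t=0.
\end{equation*}
Thus $k=K_tY$ with $Y|_\Sigma=0$. As in Lemma \ref{lem:cauchy}, $Y$ vanishes near $\Sigma$, and so the class of $k$ is zero.
\end{proof}

\section{\bf Proofs of main theorems}

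\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For the embeddings of Proposition \ref{prop:general}, Lemma \ref{lem:cauchy} gives $\HH(F^*g)\cong\OO(F^*g)\cong H^1(M,\Sigma;\KK_g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Openness follows from the upper semicontinuity of $\dim\HH$. By Theorem \ref{thm:generic}, every $g\in\mathbb E$ with $\OO(g)=0$ is a limit of nondegenerate metrics. This proves density when $\pi_1(M,\Sigma)=0$.

Now let $n\geq4$ and $\OO(g)\neq0$. By Proposition \ref{prop:general}, $g$ is a limit of metrics in general position. By Proposition \ref{prop:curve}, each of these is a limit of Einstein metrics with $\OO=0$. So $g$ is again a limit of nondegenerate metrics.

(2) This step is standard (cf. \cite{An}). If $g$ is nondegenerate, then $P$ and $\mathcal T$ are invertible. With $\Psi$ as in \eqref{eq:Psi}, the map
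\begin{equation*}
h\longmapsto\big(\Psi(h),\ \beta h|_\Sigma,\ \Pi(g+h)\big)
\end{equation*}
on $C^{3,\alpha}(M)$ has differential $\mathcal T$ at $0$, so it is a local diffeomorphism. For data $b$ near $\Pi(g)$, let $h(b)$ be the small preimage of $(0,0,b)$. By \eqref{eq:nonlineargauge}, $g+h(b)$ is Einstein. By elliptic regularity, it is smooth and depends smoothly on $b$ when $b$ is smooth.

Conversely, let $\widetilde g\in\mathbb E$ be close to $g$. Consider the map $\varphi\mapsto\beta(\varphi^*\widetilde g)$ on diffeomorphisms fixing $\Sigma$. For $\widetilde g=g$, its differential at the identity is $P$. The implicit function theorem and elliptic regularity give a smooth $\varphi$ near the identity with $\beta(\varphi^*\widetilde g)=0$. Then $\varphi^*\widetilde g=g+h(\Pi(\widetilde g))$, which proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
By Proposition \ref{prop:general}, we may assume that $g$ is in general position. Let $\mathscr C\subset\mathscr Z$ be the tangent cone at $g$. Let $g_t\in\mathbb E$ be a curve with velocity $v$, and let $k$ represent a class in $\OO(g)$. Since $(GL(g_t-g),k)=0$, Taylor's formula gives
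\begin{equation*}
0=(\mathcal E(g_t),k)=\tfrac12t^2Q_k(v,v)+o(t^2).
\end{equation*}
So $Q$ vanishes on $\mathscr C$.

By Proposition \ref{prop:curve}, $\mathscr C$ contains the regular zeros of $Q|_{\mathscr V}$, which form a nonempty submanifold of codimension $d$ in $\mathscr V$. If $\mathscr C$ were linear, each $Q_k$ would vanish on a subspace of $\mathscr V$ of codimension at most $d$. This contradicts \eqref{eq:index}. The cone $\mathscr C$ is invariant under adding $KY$ with $Y|_\Sigma=0$, so its image in the quotient by these tensors is not linear either.

For the last assertion, take a closed annulus in the space form with Einstein constant $\lambda$. Let $Z\neq0$ be a Killing field, and let $\chi$ be $0$ near one boundary sphere and $1$ near the other. Then $K(\chi Z)$ represents a nonzero class in $\OO(g)$.
\end{proof}

\subsection{Two examples}\label{sec:examples}
Theorem \ref{thm:singular} also applies to manifolds with connected boundary. Let $M$ be a flat torus $\mathbb R^n/\mathbb Z^n$, $n\geq4$, with a small ball removed. Let $\rho(x_1)$ be a periodic function with nonzero integral which vanishes near the ball. The tensor $\rho(x_1)dx_1^2$ is locally pure gauge, and its primitives change by a nonzero multiple of $\partial_1$ along the $x_1$-circle. So $\OO(g)\neq0$.

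For $n=3$, Theorem \ref{thm:main} fails on $M=T^2\times[0,1]$ with $\lambda=0$. Let $g$ be any flat metric near a flat product metric. The holonomy of a generator of $\pi_1(M)$ is a Euclidean motion near a nonzero translation. It equals $\exp Z$ for a unique Killing field $Z\neq0$ with small rotational part. Since $\pi_1(M)$ is abelian, $Z$ is invariant under the holonomy, and so it defines a Killing field on $M$. With $\chi$ as above, $K(\chi Z)$ gives $\OO(g)\neq0$. The injection $\OO(g)\to\HH(g)$ of Lemma \ref{lem:cauchy} does not use extendibility. Hence all metrics in an open subset of $\mathbb E$ are degenerate.

\end{document}
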